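# Semialgebraic Ramsey theory in fixed dimension: optimal tower height and decidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every semialgebraic predicate on points of $\mathbb R^d$, of any arity and degree, has a Ramsey function bounded by a tower of height $d+2$. This height is optimal. We also prove that Erdős–Szekeres-type statements are decidable in every dimension. Both problems were raised by Bukh and Matoušek, who solved them for $d=1$. Finally, we show that the higher-order Erdős–Szekeres function of Eliáš and Matoušek is doubly exponential for every order $k\ge3$. The main tool is a centre theorem for the non-additive measure on hyperplane arrangements introduced by Dujmović and Langerman.

## 1. Introduction

A $k$-ary *semialgebraic predicate* $\Phi$ on $\mathbb R^d$ is a Boolean combination of sign conditions on $s$ polynomials, of degree at most $D$, in the coordinates of $k$ points. It *holds everywhere* on a sequence if it holds on all increasing $k$-tuples. A sequence is *homogeneous* if $\Phi$ or $\neg\Phi$ holds everywhere on it. Let $R_\Phi(n)$ be the least $N$ such that every sequence of $N$ points has a homogeneous subsequence of length $n$. Put $\operatorname{twr}_1(x)=x$ and $\operatorname{twr}_{h+1}(x)=2^{\operatorname{twr}_h(x)}$.

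The best previous bounds are as follows.

- Conlon, Fox, Pach, Sudakov and Suk [6] proved $R_\Phi(n)\le\operatorname{twr}_{k-1}(n^C)$, extending the case $k=2$ of Alon et al. [2].
- Bukh and Matoušek [3] proved $R_\Phi(n)\le\operatorname{twr}_3(Cn)$ for $d=1$.
- Jin and Tomon [10] obtained height $2$ for $D=1$. Adibelli and Tomon [1] obtained height $3D^3$ for general $D$.
- Eliáš, Matoušek, Roldán-Pensado and Safernová [9] constructed, for every $d\ge2$, a predicate on $\mathbb R^d$ with $R_\Phi(n)\ge\operatorname{twr}_{d+2}(cn)$.

Can the height be bounded in terms of $d$ alone? The question comes from [3], is stated explicitly in [9], and is recorded as open for all $d\ge2$ in the 2026 paper [1]. We answer it with the optimal height.

**Theorem 1.** *For all $d,k,D,s$ there is $C$ such that every predicate with these parameters satisfies*
$$R_\Phi(n)\le\operatorname{twr}_{d+2}(Cn\log n)\qquad(n\ge2).$$

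A planar set with distinct $x$-coordinates is *$k$th-order monotone* if its $k$th divided differences are all nonnegative or all nonpositive. Let $\mathrm{ES}_k(n)$ be the least number of points that forces such a subset of size $n$. Eliáš and Matoušek [8] proved
$$\mathrm{ES}_k(n)\le\operatorname{twr}_k(O(n))\quad(k\ge2),\qquad \mathrm{ES}_3(2n+1)>2^{2^{n-1}}\quad(n\ge2);$$
see [4] for a recent account. They asked for the growth rate when $k\ge4$, with height $k$ as the natural guess. That guess is false for every $k\ge4$.

**Theorem 2.** *For every $k\ge3$ there are $c,C>0$ such that $2^{2^{cn}}\le\mathrm{ES}_k(n)\le2^{2^{n^C}}$ for all large $n$.*

A finite set of predicates is *Erdős–Szekeres* if, for every $n$, every sufficiently long sequence has an $n$-term subsequence on which one of the predicates holds everywhere. Bukh and Matoušek [3, Question 2] asked whether this property is decidable, and proved that it is for $d=1$.

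**Theorem 3.** *There is an algorithm that, given $d$ and a finite set of semialgebraic predicates on $\mathbb R^d$ with rational coefficients, decides whether the set is Erdős–Szekeres.*

We do not determine whether the factor $\log n$ in Theorem 1 is needed for $d\ge2$, or the best exponent $C$ in Theorem 2.

**Method.** Dujmović and Langerman [7] measure a region of $\mathbb R^m$ by the size of the largest subarrangement of hyperplanes whose vertices all lie in it. This set function is not a measure, but they show that it has centrepoints and ham-sandwich cuts. From these they extract subarrangements with well-separated vertex sets. Their bounds are Ramsey numbers of $m$-uniform hypergraphs, which is the loss we must avoid.

We apply their set function to slabs in a space of polynomial coefficients. Helly's theorem gives either a centre or two large well-separated subarrangements, and we make progress in both cases. This lets us perform Gaussian elimination on polynomials while losing a logarithm only when a new independent polynomial appears. That happens at most $d$ times, by a finite analogue of Abhyankar's inequality.

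The chains produced by this elimination are Pór's pseudo-geometric sequences [11]. He proved their existence by hypergraph Ramsey theory, extending work of Rosenthal. Reading a sign from a dominant term follows [3, 10].

## 2. Conventions

Logarithms are binary. A sequence is indexed by a finite ordered set $Q$, whose elements we call points. Polynomials are regarded as functions on $Q$. Constants depend only on the fixed parameters, never on the sequence or on coefficients.

Passing to a subset has *constant cost* if it retains $\Omega(|Q|)$ points, and *polynomial cost* if it retains $|Q|^{\Omega(1)}$ points. We use the following known fact [2, 6].

**(P)** Boundedly many binary semialgebraic predicates with bounded parameters can be made homogeneous at polynomial cost. In particular, boundedly many functions can be made monotone at polynomial cost.

A positive function $h$ is *$K$-increasing* if $h(q)\ge Kh(p)$ whenever $p<q$. A *$K$-chain* is a list of positive functions $f_1,\dots,f_m$ with every $f_{i+1}/f_i$ being $K$-increasing. A function $h$ is

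- *fast* if it has constant nonzero sign and $|h|$ or $1/|h|$ is $2$-increasing;
- *tame* if it is a constant plus a fast function;
- *flat* on a set if, for some $\lambda\ne0$, we have $|h-\lambda|\le|\lambda|/100$ on that set.

*Thinning* means discarding the first and last $j$ points and keeping every $j$th remaining point, for a large constant $j$. It has constant cost and turns $2$-increasing functions into $2^j$-increasing ones.

## 3. A centre theorem

A *system* $(g;f_1,\dots,f_m)$ of *length* $m\ge1$ consists of a function $g$ and a $(10\cdot m!)$-chain on $Q$. Its *residuals* are
$$g_c=g-\sum_i c_if_i\qquad(c\in\mathbb R^m).$$
Each $p\in Q$ defines the hyperplane $\{c:g_c(p)=0\}$.

For $p_1<\dots<p_m$, put $\pi=\prod_i f_i(p_i)$. Swapping an inverted pair in a permutation $\sigma$ multiplies $\prod_i f_{\sigma(i)}(p_i)$ by at least $10\cdot m!$. Hence every non-identity permutation contributes at most $\pi/(10\cdot m!)$, and
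$$0.9\pi\le\det(f_i(p_j))\le\operatorname{per}(f_i(p_j))\le1.1\pi.\tag{1}$$
So any $m$ of the hyperplanes meet in exactly one point, called a *vertex*.

For $|S|\ge m$, let $I(S)$ be the smallest closed interval containing the first coordinates of all vertices determined by $S$. The Dujmović–Langerman measure of a slab $J\times\mathbb R^{m-1}$ is thus the largest size of a set $S$ with $I(S)\subseteq J$. We write $|J|$ for the length of an interval.

**Lemma 4.** *Let $|S|\ge m$.*

*(a) If $|g_c|\le\rho f_1$ on $S$, then $I(S)\subseteq[c_1-2\rho,c_1+2\rho]$.*

*(b) If $p<q_1<\dots<q_m$ lie in $S$ and $c$ is the vertex of $q_1,\dots,q_m$, then $|g_c(p)|\le2|I(S)|f_1(p)$.*

*Proof.* If $z$ is the vertex of an $m$-tuple, Cramer's rule on that tuple gives
$$z_1-c_1=\frac{\det(g_c,f_2,\dots,f_m)}{\det(f_1,f_2,\dots,f_m)}.$$
For (a), bound the numerator by $\rho$ times the permanent and use (1).

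For (b), use the tuple $p,q_2,\dots,q_m$. The numerator is $g_c(p)\det(f_i(q_j))_{i,j\ge2}$. By (1), $|z_1-c_1|\ge\frac9{11}|g_c(p)|/f_1(p)$. Both $z_1$ and $c_1$ lie in $I(S)$. ∎

**Theorem 5 (centre theorem).** *For every $m$ there is $C$ with the following property. Given systems of total length at most $m$ on a nonempty set $Q$, and an integer $T\ge2$, one can choose a residual $g_c$ for each system and a set $S\subseteq Q$ such that:*

- *$|S|\ge2^{-T^C}|Q|$;*
- *in each system, no $g_c/f_i$ is flat on more than $|S|/T$ points of $S$.*

*Proof.* Put $A_0=1$, and for $m\ge1$ put
$$A=TA_{m-1},\qquad G=(3A^m)^T,\qquad A_m=2mAG.$$
Then $\log A_m=O(T^{m+1})$. We obtain $|S|\ge|Q|/A_m$ by induction on $m$. If there are no systems, take $S=Q$. If $|Q|\le A_m$, take one point and residuals vanishing there.

Now assume $|Q|>A_m$. Call $U\subseteq Q$ *large* if $|U|\ge|Q|/G$. Call $X\subseteq U$ *heavy* in $U$ if $|X|\ge|U|/A$. Heavy subsets of large sets have more than $2m$ points.

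For a closed interval $J$, let $J^*$ be the set of numbers at distance at most $20|J|$ from $J$. A *centre* of a large set $U$, for a given system, is a point common to all the intervals $I(X)^*$ with $X$ heavy in $U$.

**Case 1: some large $U$ has a centre $c_1$ for some system.** We claim that, whatever the other coordinates of $c$ are, $g_c/f_1$ is not flat on a heavy set $X$. Suppose it is flat there, with value $\lambda$. Apply Lemma 4(a) to $c+(\lambda,0,\dots,0)$. It puts $I(X)$ within distance $0.02|\lambda|$ of $c_1+\lambda$. So $I(X)^*$ lies within distance $0.82|\lambda|$ of $c_1+\lambda$ and misses $c_1$, a contradiction.

Replace this system by $(g-c_1f_1;f_2,\dots)$, or drop it if it has length one. Apply induction on $U$. We obtain $S$ with $|S|\ge|U|/A_{m-1}\ge|Q|/A_m$. The one remaining condition, on $g_c/f_1$, holds because $|U|/A\le|S|/T$.

**Case 2: no large set has a centre for any system.** By Helly's theorem on the line, for each system every large set has two heavy subsets with disjoint intervals $I(\cdot)^*$.

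Consequently, for each system, any two large sets $U,U'$ have heavy subsets $X\subseteq U$ and $X'\subseteq U'$ with $I(X)^*\cap I(X')^*=\emptyset$. Indeed, take two disjoint intervals for $U$ and two for $U'$. If both intervals for $U'$ met both intervals for $U$, they would both contain the gap between the latter, which is impossible.

Put $Q_0=Q$. For $t=1,\dots,T$, split $Q_{t-1}$ into an initial and a final segment, each containing at least a third of it. Apply the preceding observation to this pair once for each system, shrinking both sets each time. All sets involved have size at least $|Q|/(3A^m)^t$, so they are large. We obtain $B_t,Q_t\subseteq Q_{t-1}$, with $B_t$ entirely before $Q_t$, such that in every system
$$\delta_t:=\operatorname{dist}(I(B_t),I(Q_t))>20|I(Q_t)|.$$

Consider one system, of length $j$. Choose a vertex $c$ of $Q_T$ and put $h=|g_c|/f_1$. Then $c_1\in I(Q_t)$ for every $t$.

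- If $q\in B_{t'}$ with $t'>t$, Lemma 4(b) applied to $Q_t$ gives $h(q)<\delta_t/10$.
- Fewer than $j$ points of $B_t$ satisfy $h\le\delta_t/3$. Otherwise Lemma 4(a) would give a point of $I(B_t)$ within distance $2\delta_t/3$ of $c_1$.

Delete these exceptional points for every system. Each $B_t$ loses fewer than $m$ points, so it retains at least $|Q|/(2G)$ points.

For remaining points $p\in B_t$ and $q\in B_{t'}$ with $t<t'$, we have $h(p)>3h(q)$. Since $p<q$ and $f_1/f_i$ is nonincreasing, the same inequality holds for every $|g_c|/f_i$. So a set on which $g_c/f_i$ is flat meets at most one block $B_t$. Trim the $T$ blocks to the size of the smallest, and let $S$ be their union. ∎

Part (b) of the next lemma is essentially due to Jin and Tomon [10].

**Lemma 6.** *For every $s\ge1$ there is $C$ such that the following hold for all $L\ge2$.*

*(a) Let $T\ge L^C$. Suppose $s$ functions have no zeros on a nonempty set $S$, and none is flat on more than $|S|/T$ points. Then they are simultaneously fast on some $L$ points.*

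*(b) Any $s$ injective functions on at least $2^{L^C}$ points are simultaneously tame on some $L$ points.*

*Proof.* (a) For $x>0$, the set $\pm[x/2,2x]$ is covered by $200$ intervals of the form $[\lambda-|\lambda|/100,\lambda+|\lambda|/100]$. So for each $p$, at most $200s|S|/T$ points $q$ satisfy $|h(q)/h(p)|\in[1/2,2]$ for one of the functions $h$. Greedily choose at least $T/(200s)$ points containing no such pair. Fix the signs by pigeonhole and make the functions monotone by (P).

(b) Apply Theorem 5 to the systems $(y;1)$, one for each function $y$. The residuals are shifts of these functions. Delete their at most $s$ zeros and apply (a). ∎

## 4. Spanning chains

Fix a linear space $V$ of polynomials of degree at most $D$ in $d$ variables. Put $M=\dim V$ and $K=10\cdot M!$. For $u=(u_1,\dots,u_r)\in V^r$, write $u^a=\prod_i u_i^{a_i}$.

Choose an integer $H$ with
$$(H+1)^{d+1}>((d+1)DH+1)^d.$$
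By a dimension count, for every $u\in V^{d+1}$ the polynomials $u^a$ with $a\in\{0,\dots,H\}^{d+1}$ are linearly dependent. Put $H_{d+1}=H$ and $H_r=2H_{r+1}^2$ for $0\le r\le d$. Let
$$\mathcal A_r=\{a\in\mathbb Z^r\setminus\{0\}:\|a\|_\infty\le H_r\}.$$

Call $u\in V^r$ *independent* on $Q$ if no $u_i$ has a zero on $Q$ and $|u^a|$ is fast for every $a\in\mathcal A_r$. The empty tuple is independent. For independent $u$, put
$$\mathcal L(u)=\{\log|u^a|:a\in\mathcal A_r\}.$$
These functions are strictly monotone, with steps of size at least $1$.

**Lemma 7.** *A tuple $u\in V^{d+1}$ can be independent only on a set of bounded size.*

*Proof.* Take a nontrivial relation $\sum c_au^a=0$ as above, with $j\le(H+1)^{d+1}$ nonzero terms. At each point, the absolute ratio of the two largest terms lies in $[1,j]$. For a fixed pair of terms this ratio is fast, so it lies in $[1,j]$ at no more than $1+\log j$ points. Hence $|Q|\le j^2(1+\log j)$. ∎

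Let $u\in V^r$ be independent, with $r\le d$. Its *weights* are the functions
$$w=|u^a|^{1/b},\qquad a\in\mathbb Z^r,\quad\|a\|_\infty\le H_{r+1},\quad b\in\{1,\dots,H_{r+1}\},$$
indexed by their exponents $a/b$. For $r=0$ the only weight is $1$. For distinct weights we have $b'a-ba'\in\mathcal A_r$, and so
$$bb'\log(w/w')\in\mathcal L(u).\tag{2}$$

A *$u$-chain* is a $K$-chain $f_1,\dots,f_m\in V$, with $m\le M$, such that $|f_i/w_i-1|\le1/100$ for distinct weights $w_i$. It is *spanning* on $S$ if every element of $V$ agrees on $S$ with a linear combination of the $f_i$.

**Lemma 8.** *There is $C$ such that the following holds for $r\le d$ and $n,L\ge2$. If $u\in V^r$ is independent on $Q$ and $|Q|\ge n2^{L^C}$, then either*

*(i) some $n$ points of $Q$ carry a spanning $u$-chain; or*

*(ii) there are $h\in V$ and $L$ points of $Q$ on which $(u,h)$ is independent and all members of $\mathcal L(u)$ are tame.*

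*Proof.* By (2), after thinning, the weights in a suitable order form a $2K$-chain. So elements of $V$ that approximate distinct weights to within $1\%$ form a $K$-chain in the corresponding order.

Put $T=L^{C_1}$ for a large constant $C_1$. We process a basis of $V$ one element at a time. We maintain a subset of $Q$ and a $u$-chain on it, initially empty, whose span contains the restrictions of the elements processed so far.

Let $g$ be the next basis element. Apply Theorem 5 to the system formed by $g$ and the current chain, together with the systems $(\psi;1)$ for $\psi\in\mathcal L(u)$. We obtain a set $S$, a residual $h\in V$ of $g$, and shifts $\psi-c_\psi$. If the chain is empty, omit the first system and put $h=g$. There are three cases.

**(A) $h$ vanishes on at least half of $S$.** Restrict to its zeros. There $g$ lies in the span of the current chain.

**(B) For some weight $w$, the function $h/w$ is flat on more than $2|S|/T$ points, with value $\lambda$.** Suppose $w$ is the weight of a current chain element $f_i$. On these points,
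$$h/f_i\in\lambda\,[0.99/1.01,\ 1.01/0.99].$$
Then $h/f_i$ is flat on at least half of them, with value $\lambda/1.01$ or $\lambda/0.99$. This contradicts Theorem 5. So $w$ is a new weight. Restrict to these points and insert $h/\lambda$ into the chain. Its span now contains $g$.

**(C) Neither case occurs.** Delete the zeros of $h$ and the boundedly many zeros of the $\psi-c_\psi$. At least $|S|/3$ points remain, since $S$ is large by the count below. None of the functions $h/w$ and $\psi-c_\psi$ is flat on more than a fraction $6/T$ of them. By Lemma 6(a), all these functions are fast on some $L$ points.

Let $(a,b)\in\mathcal A_{r+1}$. If $b\ne0$, then $|u^ah^b|=|h/w|^b$ for the weight $w=|u^a|^{-1/b}$, so it is fast. If $b=0$, it is fast by hypothesis. Thus (ii) holds.

If (C) never occurs, the chain is spanning after $M$ steps. Each step shrinks the set by a factor at most $T2^{T^{O(1)}}$. So for large $C$, all the sets above contain at least $n$ points and exceed any required constant size. This gives (i). ∎

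**Theorem 9.** *There is $C$ such that, for $L\ge2$, every sequence of $\operatorname{twr}_{d+1}(L^C)$ points in $\mathbb R^d$ has an $L$-term subsequence carrying an independent tuple $u\in V^r$, with $r\le d$, and a spanning $u$-chain. Moreover, with $r'=\min(r,d-1)$, all members of $\mathcal L(u_1,\dots,u_{r'})$ are tame on it.*

*Proof.* For a large constant $C_1$, put $N_d=C_1L$ and $N_r=2^{N_{r+1}^{C_1}}$ for $r<d$. Then $N_0\le\operatorname{twr}_{d+1}(L^{O(1)})$. Start with the empty tuple on $N_0$ points.

Suppose $u\in V^r$ is independent on $N_r$ points, with $r<d$. Apply Lemma 8 with $N_{r+1}$ in place of $L$, and with $n=2^{L^{O(1)}}$ large enough for Lemma 6(b). In outcome (i), Lemma 6(b) makes $\mathcal L(u)$ tame on $L$ points, and we are done. In outcome (ii), continue with $r+1$.

If we reach $r=d$, then $\mathcal L(u_1,\dots,u_{d-1})$ is already tame. Apply Lemma 8 with $n=L$, taking its other parameter to be a constant larger than the bound of Lemma 7. Outcome (ii) is impossible, so (i) holds. ∎

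**Proof of Theorem 2.** Apply Theorem 9 with $d=2$, $L=n$ and $V=\operatorname{span}(1,x,\dots,x^{k-1},y)$, ordering the points by $x$. A $k$th divided difference has the sign of the determinant with columns $(1,x_j,\dots,x_j^{k-1},y_j)^{\mathsf T}$. On our subsequence, this matrix is a fixed $(k+1)\times m$ matrix times $(f_i(p_j))$. If $m\le k$, all these determinants vanish. If $m=k+1$, they have a common sign by (1). This proves the upper bound.

For the lower bound, consider $2n$ points that are $k$th-order monotone, with $n\ge k$. Their consecutive $(k-1)$st divided differences form a monotone sequence. They therefore have a common weak sign on the first $n$ points or on the last $n$ points. Every divided difference is a convex combination of the consecutive ones of the same order within its span. Hence $\mathrm{ES}_{k-1}(n)\le\mathrm{ES}_k(2n)$, and the lower bound follows from the case $k=3$ in [8]. ∎

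## 5. Proof of Theorem 1

After taking logarithms, comparisons between products of chain elements are linear. Theorem 9 and the semilinear Ramsey theorem of [10] would therefore give height $d+2$ with $n^C$ on top. The next two lemmas give $Cn\log n$ instead. The first is an off-diagonal form of the doubling-differences argument of [3].

**Lemma 10.** *Let $y$ be strictly monotone on $Q$, with $|Q|\ge\binom{a+b}a$. Then there is $q\in Q$ such that $|y-y(q)|$ is fast and decreasing on $a$ points before $q$, or fast and increasing on $b$ points after $q$.*

*Proof.* The case $ab=0$ is trivial. Otherwise, split $Q$ at the midpoint of the extreme values of $y$. Either the later part has at least $\binom{a+b-1}{a-1}$ points, or the earlier part has at least $\binom{a+b-1}a$ points.

In the first case, apply induction with $(a-1,b)$ to the later part. If it gives the decreasing alternative, prepend the first point of $Q$. There $|y-y(q)|$ is at least twice as large as at any point of the later part preceding $q$. The second case is symmetric. ∎

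**Lemma 11.** *Fix a finite set $\Lambda$ of nonzero reals. Let $\mathcal Y_0,\mathcal Y_1$ be sets of boundedly many strictly monotone functions on $Q$. Suppose that the members of $\mathcal Y_0$, and the differences of distinct members of $\mathcal Y_1$, are tame. Consider boundedly many functions*
$$\ell(p_1,\dots,p_k)=\gamma+\sum_{t\in J}\lambda_ty_t(p_t),$$
*where $\gamma\in\mathbb R$, $\emptyset\ne J\subseteq[k]$, $\lambda_t\in\Lambda$ and $y_t\in\mathcal Y_0\cup\mathcal Y_1$. If $n\ge2$ and $|Q|\ge n^{Cn}$ for a suitable constant $C$, there are $n$ points on whose increasing tuples each $\ell$ has constant nonzero sign.*

*Proof.* Write each of the given tame functions as a constant plus a fast part. Let $\mathcal E$ be the set of absolute values of these fast parts. The *range* of a function is the smallest interval containing its values. Call a family of positive fast functions *aligned* if, for any members $e,e'$, the sign of $e(p)-e'(q)$ is the same for all $p<q$.

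If $\mathcal Y_1$ is empty, align $\mathcal E$ by (P) and go to Step 3.

**Step 1: taming one more function.** By (P), we may assume that $\mathcal E$ is aligned and that some $y_0\in\mathcal Y_1$ satisfies
$$|y_0(p)-y_0(q)|\le|y(p)-y(q)|\quad\text{for all }p,q\text{ and all }y\in\mathcal Y_1.\tag{3}$$

An increasing and a decreasing function have disjoint ranges on each side of the place where they cross. So at constant cost we make the ranges of the increasing members of $\mathcal E$ disjoint from those of the decreasing members.

The endpoints of these ranges cut $\mathbb R$ into boundedly many points and open intervals. By (P), we may assume that all the numbers $|y_0(p)-y_0(q)|$ with $p\ne q$ lie in one such piece $Z$. Then $Z$ misses the ranges of all decreasing members, or of all increasing members. Reversing the order of $Q$ if necessary, assume the former. The cost so far is polynomial.

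Apply Lemma 10 to $y_0$ with $a=C_1n$ and $b=n^{C_1}$, noting that $\binom{a+b}a=n^{O(n)}$. Put $h_0=y_0-y_0(q)$.

- If $|h_0|$ is fast and increasing on $b$ points, align $\mathcal E\cup\{|h_0|\}$ by (P).
- If $|h_0|$ is fast and decreasing on $a$ points, its range lies in $Z$ and misses the ranges of the decreasing members of $\mathcal E$. At constant cost it also misses those of the increasing members. The enlarged family is then aligned.

In both cases we retain any desired constant multiple of $n$ points by taking $C_1$ large. Add $|h_0|$ to $\mathcal E$. The remaining steps have constant cost.

**Step 2: excluding cancellation.** Thin so that every member of $\mathcal E$ changes by a factor at least $100$ at each step. Any other $y\in\mathcal Y_1$ is a constant plus $h_0+h$, where $h$ is fast and $|h|\in\mathcal E$. We claim that
$$|h_0+h|\ge\tfrac13\max(|h_0|,|h|)$$
at all but at most one point.

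This is clear at $q$ unless $|h_0(q)|$ and $|h(q)|$ are within a factor $2$. If $|h_0|$ and $|h|$ run in opposite directions, that happens at most once. If they run in the same direction, let $p$ be the neighbour of $q$ at which both are smaller. It exists for all but one $q$. With $x=\max(|h_0(q)|,|h(q)|)$, inequality (3) gives
$$|(h_0+h)(q)|\ge|y(q)-y(p)|-\frac x{50}\ge|h_0(q)-h_0(p)|-\frac x{50}\ge\frac x3.$$

Delete the exceptional points. By pigeonhole, fix the sign of $h_0+h$ and which of $|h_0|,|h|$ is larger.

**Step 3: a dominant summand.** Every $y\in\mathcal Y_0\cup\mathcal Y_1$ is now a constant plus $\theta e$, where $e\in\mathcal E$ and $\theta$ is a function of constant sign with $1/3\le|\theta|\le2$. Hence
$$\ell=\gamma'+\sum_{t\in J}\lambda_t\theta_t(p_t)e_t(p_t).$$

Let $B$ be a large constant. After thinning, each aligned inequality between $e(p)$ and $e'(q)$ holds with a factor $B$ to spare. To see this, move $p$ through the discarded points in the direction that tightens the inequality.

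Each $e$ is within a factor $B$ of a given $|\gamma'|$ at only boundedly many points. So we can restrict to an interval of $Q$ on which, for each $e$ and $\gamma'$, either $e>B|\gamma'|$ throughout or $Be<|\gamma'|$ throughout.

For each $\ell$, one fixed member of the list $|\gamma'|,\ e_t(p_t)$ $(t\in J)$ now exceeds all the others by a factor $B$ on every increasing tuple. Its summand determines the sign of $\ell$. ∎

Now let $V$ be the space of all polynomials of degree at most $D$. Suppose $f_1,\dots,f_m$ is spanning on $S$. Write each monomial of $V$ as a combination of the $f_i$ plus a remainder vanishing on $S$. Let $g$ be the sum of the squares of these remainders. Each polynomial $F$ defining $\Phi$ then has an expansion
$$F(x_1,\dots,x_k)=\sum_{\sigma\in[m]^k}c_\sigma\prod_{t=1}^k f_{\sigma_t}(x_t)\quad\text{whenever all }g(x_t)=0.\tag{4}$$
Here $\deg g\le2D$ and $g$ vanishes on $S$. The *terms* of $F$ are the summands with $c_\sigma\ne0$.

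**Proposition 12.** *For every $W\ge1$ there is $C$ such that, for $n\ge2$, every sequence of $\operatorname{twr}_{d+2}(Cn\log n)$ points has an $n$-term subsequence with a spanning chain and expansions (4) as follows. Each $F$ either has no terms, or has one fixed term that exceeds $W$ times every other term, in absolute value, on all increasing $k$-tuples.*

*Proof.* Apply Theorem 9 with $L=n^{C_1n}$, for a large constant $C_1$. This needs $\operatorname{twr}_{d+2}(O(n\log n))$ points. Fix the expansions (4), and let $w_i$ be the weight of $f_i$.

If $r<d$, put $\mathcal Y_0=\mathcal L(u)$ and $\mathcal Y_1=\emptyset$. If $r=d$, put
$$\mathcal Y_0=\{\log|u^a|:a\in\mathcal A_d,\ a_d=0\},\qquad
\mathcal Y_1=\{a_d^{-1}\log|u^a|:a\in\mathcal A_d,\ a_d\ne0\}.$$
The members of $\mathcal Y_0$ are tame. The difference of two distinct members of $\mathcal Y_1$ is a nonzero multiple of $\log|u^{a'_da-a_da'}|$. This exponent vector is nonzero, has last coordinate zero, and has norm at most $2H_d^2=H_{d-1}$. So the difference is also tame.

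For distinct terms $\sigma,\tau$ of the same $F$, consider
$$\ell_{\sigma\tau}=\log|c_\sigma/c_\tau|+\sum_{t:\,\sigma_t\ne\tau_t}\log\frac{w_{\sigma_t}(p_t)}{w_{\tau_t}(p_t)}.$$
By (2), Lemma 11 applies. It gives a large constant multiple of $n$ points on which every $\ell_{\sigma\tau}$ has constant sign.

Each nonconstant summand is monotone, with steps bounded below by a positive constant. So after thinning we have $|\ell_{\sigma\tau}|>k+\log W$. Otherwise, moving one argument through the discarded points would change the sign.

Replacing the $w_i$ by the $f_i$ changes $\ell_{\sigma\tau}$ by at most $k$. Thus the absolute values of the terms of $F$ occur in a fixed order, with ratios greater than $W$. ∎

Take $W=M^k$. Each $F$ then vanishes on all increasing tuples, or always has the sign of the coefficient of its dominant term. The subsequence is homogeneous, which proves **Theorem 1**. ∎

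## 6. Proof of Theorem 3

Call a predicate *extensible* if it holds everywhere on arbitrarily long real sequences. Pad the given predicates with dummy final arguments to a common arity $k\ge2$, and let $\Psi$ be the conjunction of their negations.

If $\Psi$ is extensible, dropping the last $k$ points of its sequences shows that the set is not Erdős–Szekeres. If $\Psi$ is not extensible, Ramsey's theorem shows that the set is Erdős–Szekeres. So we must decide whether $\Psi$ is extensible.

For each fixed length, the existence of a sequence is decidable by Tarski's theorem. Hence non-extensibility can be confirmed by a search. It remains to give checkable certificates of extensibility.

A *linear predicate* is a Boolean combination of sign conditions on homogeneous linear forms with integer coefficients. Finitely many such conditions are satisfiable in one nontrivial divisible ordered abelian group if and only if they are satisfiable in all of them.

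**Lemma 13.** *Extensibility of linear predicates on $\mathbb R^m$ is decidable.*

*Proof.* A *template* is a formal sequence
$$z_t=\sum_j w_jY_j+\sum_i v_iX_{i,t},$$
with at most $m$ summands in each sum and with $w_j,v_i\in\mathbb R^m$, together with a linear order on the symbols $Y_j,X_{i,t}$. We require that:

- the comparison of $Y_j$ with $X_{i,t}$ depends only on $j,i$;
- the comparison of $X_{i,t}$ with $X_{i',t'}$ depends only on $i,i'$ and the sign of $t-t'$.

There are finitely many such comparison rules, and their consistency can be checked on three values of $t$.

Give a linear form in $z_{t_1},\dots,z_{t_k}$ the sign of the coefficient of its largest symbol, or sign zero if no symbol occurs. This sign is the same for all increasing tuples. By Tarski's theorem, we can decide whether some template satisfies the predicate. If one does, substituting rapidly increasing positive numbers for the symbols gives real sequences of every length. It remains to prove the converse.

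Suppose the predicate is extensible. By Ramsey's theorem and compactness, it holds everywhere on an *indiscernible* sequence $(z_t)_{t\in\mathbb Q}$ in $\Gamma^m$, for some ordered real vector space $\Gamma$. This means that the sign of every real linear form in the $z_t$ depends only on the order of the indices.

Write $x\ll y$ if $N|x|<|y|$ for all integers $N$. Nonzero elements are in the same *class* if neither is $\ll$ the other. In that case $x-\lambda y\ll y$ for some real $\lambda$. By elimination, every finite-dimensional subspace of $\Gamma$ has a basis of positive elements in distinct classes.

Choose a basis $a_1,\dots,a_m$ of the linear forms on $\mathbb R^m$ so that the elements $a_i(z_1-z_0)$ are positive and in distinct classes for $i\le r$, and zero for $i>r$.

Fix $i\le r$ and put $\Delta(s,t)=a_i(z_t-z_s)$. For $s<t<u$, the elements $\Delta(s,t)$ and $\Delta(t,u)$ are in different classes. Otherwise they would be within a fixed factor $N$ for all triples. Splitting $[t,u]$ into more than $N^2$ parts, each contributing at least $\Delta(s,t)/N$, would give a contradiction.

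So either $\Delta(s,t)\ll\Delta(t,u)$ always holds, or the reverse always holds. Put $b_i=a_i(z_0)$ in the first case and $b_i=a_i(z_1)$ in the second. On $(0,1)$, the function $e_i(t)=a_i(z_t)-b_i$ has constant sign, and its class is strictly monotone in $t$. For $i>r$, let $b_i$ be the constant value of $a_i(z_t)$.

The classes of all the $e_i(t)$ are distinct. Indeed, if $e_i(s)$ and $e_{i'}(t)$ shared a class with $s\ne t$, indiscernibility would let us vary $s$ without changing the class of $e_i(s)$. If they shared a class with $s=t$ and $i\ne i'$, they would do so for all $t$. Both would then use the same endpoint, $0$ or $1$, contradicting the choice of the $a_i$.

Take a positive basis $(Y_j)$ of the span of the $b_i$, in distinct classes. Restrict $t$ to a subinterval of $(0,1)$ on which no class of an $e_i(t)$ meets or crosses the class of a $Y_j$. With $X_{i,t}=|e_i(t)|$, ordering the symbols by class gives a template satisfying the predicate. ∎

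Let RCVF be the theory of real closed fields $\mathcal K$ with a proper convex valuation ring. Write $\nu:\mathcal K^\times\to\Gamma$ for the negative of the valuation, so that $\nu(x)$ grows with $|x|$, and put $\nu(0)=-\infty$. The group $\Gamma$ is nontrivial and divisible.

Cherlin and Dickmann [5] proved that RCVF is complete and decidable, and eliminates quantifiers in the language of ordered rings with the relation $\nu(x)\le\nu(y)$. We need the following standard consequence.

**Lemma 14.** *Every subset of $\Gamma^m$ definable in the valued field $\mathcal K$ has the form $\{z:\theta(b,z)\}$, for a linear predicate $\theta$ and a tuple $b$ from $\Gamma$. If the set is definable without parameters, no $b$ is needed.*

*Proof.* Its preimage in $\mathcal K_{>0}^m$ is defined by signs and $\nu$-comparisons of finitely many nonzero polynomials $P=\sum c_ax^a$. Let $N$ exceed their degrees.

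Given $z$, choose $y_i>0$ with $\nu(y_i)=z_i$. Put $x_i=y_it^{N^i}$, where $t>0$ is sufficiently large subject to $\nu(t)=0$. Then $\nu(x_i)=z_i$. Among the monomials of $P$ maximizing $\nu(c_a)+a\cdot z$, the one maximizing $\sum a_iN^i$ exceeds twice the sum of all the others in absolute value at $x$. It therefore determines the sign and the $\nu$-value of $P(x)$.

So membership of $z$ depends only on comparisons between the quantities $\nu(c_a)+a\cdot z$. Without parameters, the nonzero $c_a$ are integers and $\nu(c_a)=0$. ∎

Let $D$ bound the degrees in $\Psi$. A *certificate* consists of linear predicates $\beta(b)$, $\theta(b,z)$ and $\chi(b,z_1,\dots,z_k)$, where $z$ and the $z_t$ have some common length $m$. Let $\Theta(b)$ be the following first-order statement about the valued field.

> There are polynomials $g,f_1,\dots,f_m$ of degree at most $2D$ such that, with $X=\{p\in\mathcal K^d:g(p)=0,\ f_i(p)>0\text{ for all }i\}$ and $\phi(p)=(\nu(f_i(p)))_i$:
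>
> - every $z$ satisfying $\theta(b,z)$ lies in $\phi(X)$;
> - for $p_1,\dots,p_k\in X$, the condition $\chi(b,\phi(p_1),\dots,\phi(p_k))$ implies $\Psi(p_1,\dots,p_k)$.

The certificate is *valid* if both of the following hold.

1. RCVF proves $\forall b\,(\beta(b)\Rightarrow\Theta(b))$.
2. For every $n$ there are real $b,z_1,\dots,z_n$ satisfying $\beta(b)$, all the conditions $\theta(b,z_t)$, and $\chi(b,\cdot)$ on all increasing $k$-tuples.

Condition 1 is decidable by [5]. Condition 2 is decidable by Lemma 13, applied to the points $(b,z_t)$ with the added requirement that their $b$-parts agree.

**A valid certificate implies extensibility.** Take any model of RCVF and any $n$. Transfer a solution of condition 2 to $\Gamma$. By condition 1, it lifts to $n$ points of $\mathcal K^d$ on which $\Psi$ holds everywhere. By Tarski's transfer principle, such points exist in $\mathbb R^d$.

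**An extensible predicate has a valid certificate.** For each $n$, apply Proposition 12 with $W=n$ to a sufficiently long sequence on which $\Psi$ holds everywhere. Take a nonprincipal ultraproduct. This gives a real closed field $\mathcal K$ whose finite elements form a proper convex valuation ring. The chain length, the sets of terms and the dominant terms have only finitely many possibilities, so they are fixed on a set belonging to the ultrafilter.

We obtain polynomials $g,f_i$ over $\mathcal K$, expansions (4), and an infinite sequence $p_1,p_2,\dots$ in $X$ on which $\Psi$ holds everywhere. On its increasing tuples, each dominant term has strictly larger $\nu$-value than the other terms of its polynomial.

Let $\chi$ express these strict inequalities. It is a linear predicate in the $\phi(p_t)$ and the parameters $\nu(c_\sigma)$. By (4), on $X^k$ it forces every $F$ to have the same sign as on our sequence, and so it implies $\Psi$.

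By Lemma 14, $\phi(X)$ is defined by a linear predicate $\theta$ with parameters in $\Gamma$. Collect the parameters of $\theta$ and $\chi$ into one tuple $b$. Then $\Theta(b)$ holds.

By the parameter-free part of Lemma 14, $\Theta$ is equivalent in $\mathcal K$ to a linear predicate $\beta$. Completeness of RCVF gives condition 1. The elements $b$ and $z_t=\phi(p_t)$ solve the conditions in 2 over $\Gamma$, so real solutions exist for every $n$. The certificate is valid.

Finally, search in parallel for a valid certificate and for a length at which $\Psi$ admits no sequence. Exactly one search terminates. This proves **Theorem 3**. ∎
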